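\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Per}{Per}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[Minimizers with rough potentials]{One-dimensional symmetry of phase transition minimizers with lower semicontinuous double well potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimension $n\leq 7$, every entire minimizer $u:\R^n\to[-1,1]$ of $\int\frac1p|\nabla u|^p+W(u)$ is one-dimensional. Here $1<p<\infty$, and $W$ is any bounded, lower semicontinuous function which vanishes at $\pm1$ and is positive in between. This extends Savin's theorem to potentials for which there is no Euler--Lagrange equation, and it requires neither a growth nor a monotonicity condition at the wells. The same conclusion holds for monotone minimizers when $n=8$, and for asymptotically flat minimizers in every dimension. We also establish Modica's estimate in this generality.\\

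\textbf{MSC2020}: Primary 35B08, 35B06; Secondary 35B51, 35J92, 35R35, 49Q05.
\textbf{Keywords}: De Giorgi conjecture, phase transition, nonsmooth potential, comparison principle, improvement of flatness.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we classify, up to dimension seven, the \emph{entire minimizers} of the energy
\begin{equation}\label{ene}
E(v,A):=\int_A \LL(v)\,\dd x,\qquad \LL(v):=\frac1p|\nabla v|^p+W(v),\qquad A\subset\R^n,
\end{equation}
where $n\geq2$, $1<p<\infty$, and $W:[-1,1]\to[0,\infty)$ is a double well potential which is only bounded and lower semicontinuous (cf. Theorem \ref{th1} below). The potential may jump at a dense set of values, so that a dense family of level sets of a minimizer consists of free boundaries. It may also vanish to infinite order at the wells, or have infinitely many local minima accumulating there. Nonsmooth potentials have a long history in this subject. We mention the work of Caffarelli and C\'ordoba \cite{cc1,cc2} on the family $(1-u^2)^\alpha$, $0\leq\alpha\leq2$, which joins the Allen--Cahn equation to a free boundary problem of Bernoulli type.

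Let us recall the classical case $p=2$, $W(u)=\frac14(1-u^2)^2$. De Giorgi conjectured that the bounded solutions of
\begin{equation}\label{ac}
\Delta u=W'(u)\quad\text{in }\R^n
\end{equation}
which are increasing in one direction are one-dimensional, at least if $n\leq8$. This was proved for $n=2$ in \cite{gg}, and for $n=3$ in \cite{ac,aac}. Savin \cite{savin1} then showed that minimizers are one-dimensional for $n\leq7$, and that the conjecture holds for $n\leq 8$ when $u\to\pm1$ in the direction of monotonicity. Another proof is due to Wang \cite{wang}. Both dimensions are optimal \cite{lww,dkw}. Savin's theorem was extended to the $p$-Laplacian in \cite{vss}, for smooth potentials behaving like $(1-u^2)^p$, and we refer to \cite{val,savin2} for models with free boundaries. For wells which are more degenerate than this, even the density estimates, which are the first step of the proof, are delicate (cf. \cite{dfv,sz}).

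As far as we know, the available proofs of Savin's theorem use the Euler--Lagrange equation in the region $\{|u|<1\}$, together with a prescribed behaviour of $W$ at the wells. We shall see that neither is needed.

Our main tool is a variational comparison principle (Lemma \ref{lcomp}), in which $W$ is never differentiated. It combines a calibration inequality with the device used in \cite{smy} for lower semicontinuous potentials, namely a comparison of energies made strict by a small perturbation of $W$. We apply it to the union of the balls $B(x,r(x))$, where the radius $r(x)$ is a suitable function of $u(x)$. However rough $W$ is, the boundary of this union satisfies a mean curvature inequality (Lemma \ref{lcurv}), and the rest of the argument takes place on this boundary. The scheme of improvement of flatness, and the estimate of a contact set through a Jacobian close to $1$, are due to Savin \cite{savin1,savin2,savin3}. Barriers built from distance functions are classical (cf. \cite{ess}). For Modica's estimate, we adapt the two-point method of Andrews and Xiong \cite{ax}.

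\section{Main results}

Throughout the paper, $p':=\frac p{p-1}$, and $W:[-1,1]\to[0,\infty)$ satisfies
\begin{itemize}
\item[$\mathbf{H_1}$] $W$ is bounded and lower semicontinuous,
\item[$\mathbf{H_2}$] $W(\pm1)=0$, and $W>0$ on $(-1,1)$.
\end{itemize}
In particular, $W$ has a positive lower bound on each compact subset of $(-1,1)$. A function $u\in W^{1,p}_{\mathrm{loc}}(\R^n;[-1,1])$ is called a \emph{minimizer} if $E(u,B)\leq E(v,B)$ for every ball $B$, and every $v\in W^{1,p}(B;[-1,1])$ with $v-u\in W^{1,p}_0(B)$. Minimizers are continuous (cf. Lemma \ref{lcont}).

Given a Lipschitz function $m$ on $[-1,1]$, we set
\begin{equation}\label{omega}
\omega_m:=\big(p'(W+m)^+\big)^{1/p}.
\end{equation}
If $m\leq1$, then $\omega_m^{p-1}\leq M:=(p'(1+\sup W))^{1/p'}$. Suppose that $\omega_m>0$ on an interval $(s_1,s_2)$, and let $G$ be a primitive of $1/\omega_m$ there. The corresponding \emph{profile} is the inverse function $G^{-1}$, extended to $\R$ by the constants $s_1$ and $s_2$ where necessary. It is Lipschitz, and it solves $\gamma'=\omega_m(\gamma)$ a.e. on $\{s_1<\gamma<s_2\}$. For $m=0$, we obtain the heteroclinic orbit
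\[
g:=G_0^{-1},\qquad G_0(s):=\int_0^s\frac{\dd t}{\omega_0(t)},\quad |s|<1.
\]

\begin{theorem}\label{th1}
Assume $\mathbf{H_1}$ and $\mathbf{H_2}$, and let $u\not\equiv\pm1$ be a minimizer. If $n\leq7$, or if $n=8$ and $u$ is nondecreasing in some direction, then $u(x)=g(x\cdot e+c)$ for a unit vector $e$ and a constant $c$.
\end{theorem}

The restriction on the dimension only comes from the theory of minimal surfaces, since we have

\begin{theorem}\label{th2}
Assume $\mathbf{H_1}$ and $\mathbf{H_2}$, and let $u$ be a minimizer in $\R^n$, $n\geq2$. If $u(R_jx)\to\sign x_n$ in $L^1_{\mathrm{loc}}(\R^n)$ along some sequence $R_j\to\infty$, then $u(x)=g(x_n+c)$ for a constant $c$.
\end{theorem}

\begin{remark}
These theorems apply, for every $p$, to the potentials $(1-u^2)^\alpha$ with any $\alpha>0$, to $\exp(-1/(1-u^2))$, and to all lower semicontinuous step functions satisfying $\mathbf{H_2}$. They show that the set $\{u=1\}$ is a half-space if $\int_0^1W^{-1/p}<\infty$, and is empty otherwise.
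\end{remark}

We shall also need the gradient bound proved for smooth potentials by Modica \cite{mod1} when $p=2$, and in \cite{cgs} for other values of $p$.

\begin{proposition}\label{prop1}
Under $\mathbf{H_1}$ and $\mathbf{H_2}$, every minimizer satisfies $|\nabla u|^p\leq p'W(u)$ a.e. Moreover, $r\mapsto r^{1-n}E(u,B_r(x))$ is nondecreasing for every $x\in\R^n$.
\end{proposition}

Next, we introduce the comparison functions with which flatness is measured. Given a parameter $\eta\in(0,\frac1{128})$, let $\beta:=\eta^2/(2nM)$, and let $\mu$ be the odd Lipschitz function on $[-1,1]$ such that
\begin{equation}\label{mu}
\mu'(s)=\begin{cases}
4\eta&\text{if }|s|<\frac12,\\
0&\text{if }\frac12<|s|<1-\beta,\\
-\eta/\beta&\text{if }1-\beta<|s|<1.
\end{cases}
\end{equation}
Thus $\eta\leq\mu\leq2\eta$ on $[\frac12,1]$. We only consider numbers $a>0$ so small that $a\leq1$, and $W>4a$ on $[-1+\beta/2,1-\beta/2]$. Let $s_a$ be the largest $s$ for which $W(s)+a\mu(s)\leq0$. It exists by $\mathbf{H_1}$, and $s_a<-1+\beta/2$. We set
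\[
G_a(s):=\int_0^s\frac{\dd t}{\omega_{a\mu}(t)}\quad\text{for }s_a<s\leq1,\qquad g_a^+:=G_a^{-1}.
\]
Our hypotheses are invariant under the symmetry
\begin{equation}\label{sym}
u(x)\mapsto-u(-x),\qquad W(s)\mapsto W(-s),
\end{equation}
and we put $g_a^-(t):=-\tilde g_a^+(-t)$, where $\tilde g_a^+$ is the function $g_a^+$ of the potential $W(-s)$. Since $\mu(s)$ has the sign of $s$, the function $g_a^+$ increases with $a$, the function $g_a^-$ decreases with $a$, and $g_a^-\leq g\leq g_a^+$. As $a\to0$, we have $G_a\to G_0$ locally uniformly in $(-1,1)$, and $g_a^\pm\to g$ locally uniformly in $\R$.

We say that $u$ is \emph{$(R,\theta)$-flat} in the direction of the unit vector $e$ if, with $a=\theta/R^2$,
\begin{equation}\label{flat}
g_a^-(x\cdot e-\theta)\leq u(x)\leq g_a^+(x\cdot e+\theta)
\end{equation}
holds in the cylinder $\{|x-(x\cdot e)e|<R,\ |x\cdot e|<\eta/a\}$.

\begin{proposition}\label{prop2}
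Assume $\mathbf{H_1}$ and $\mathbf{H_2}$. There exist $\tau\in(0,\frac18]$ and $\eta\in(0,\frac1{128})$, and for every $\theta_0>0$ there exists $\epsilon_0>0$, with the following property. If a minimizer $u$ with $u(0)=0$ is $(R,\theta)$-flat in some direction, and $\theta_0\leq\theta\leq\epsilon_0R$, then $u$ is $(\tau R,\tau\theta/2)$-flat in some direction.
\end{proposition}

Section \ref{sec3} contains the proofs of these four statements. In section \ref{sec4}, which is independent of section \ref{sec3}, we check that several standard properties of minimizers remain valid under $\mathbf{H_1}$ and $\mathbf{H_2}$. We write $x=(x',x_n)$, and denote by $B'_r$ the ball of radius $r$ centered at the origin of $\R^{n-1}$. Unless otherwise stated, $C$ denotes a constant depending only on $n$, $p$ and $W$.

\section{Proofs of Propositions \ref{prop1} and \ref{prop2}, and Theorems \ref{th1} and \ref{th2}}\label{sec3}

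In this section, $u$ always denotes a minimizer. We begin with the comparison principle.

\begin{lemma}\label{lcomp}
Let $A$ be a ball, and let $\psi:\overline A\to[-1,1]$ and $\nu:\overline A\to\R^n$ be Lipschitz, with $|\nu|\leq1$, and $u\leq\psi$ on $\partial A$. Let $m$ be Lipschitz, and $\omega:=\omega_m$. Suppose that for a.e. $x\in N:=A\cap\{u>\psi\}$, we have
\[
|\nabla\psi|=\nu\cdot\nabla\psi=\omega(\psi),\qquad (W+m)(u)\geq0,
\]
and
\begin{equation}\label{strict}
\omega(s)^{p-1}\dv\nu(x)+m'(s)<0\quad\text{for a.e. }s\in(\psi(x),u(x)).
\end{equation}
Then $u\leq\psi$ in $A$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a primitive of $\omega^{p-1}$. The chain rule $\nabla\Omega(v)=\omega(v)^{p-1}\nabla v$ holds a.e. for Sobolev functions $v$, because $\nabla v=0$ a.e. on the preimage of a null set. By Young's inequality,
\[
\LL(u)\geq\nu\cdot\nabla\Omega(u)-m(u)\quad\text{a.e. in }N.
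\]
On the other hand, $\LL(\psi)\leq\nu\cdot\nabla\Omega(\psi)-m(\psi)$ a.e. in $N$. Indeed, equality holds where $\omega(\psi)>0$, while elsewhere $\nabla\psi=0$ and $(W+m)(\psi)\leq0$. We compare $u$ with $\min(u,\psi)$. Since $\Omega(u)-\Omega(\min(u,\psi))\in W^{1,p}_0(A)$, an integration by parts gives
\[
0\geq E(u,N)-E(\psi,N)\geq-\int_N\int_{\psi(x)}^{u(x)}\big(\omega(s)^{p-1}\dv\nu(x)+m'(s)\big)\,\dd s\,\dd x.
\]
In view of \eqref{strict}, the open set $N$ is empty.
\end{proof}

When $W+m$ vanishes, a profile may take an arbitrarily long time to reach its final value. We shall avoid this by averaging over a parameter, using the elementary inequality
\begin{equation}\label{aver}
\frac1b\int_b^{2b}(w-\kappa)^{-1/p}\,\mathbf 1_{\{\kappa<w\}}\,\dd\kappa\leq p'\,b^{-1/p},\qquad w\in\R,\ b>0.
\end{equation}
The following radial bound takes the place of the usual decay estimates near the wells. For potentials which are monotone near a well, optimal radial bounds are given in \cite{smy}.

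\begin{lemma}\label{ldecay}
Let $0<\delta<\frac12$ and $r\geq C$. If $u\leq-1+\delta$ in $B_r(x_0)$, then there is $s_*\in[-1,-1+\delta]$ such that $u(x_0)\leq s_*$ and $W(s_*)\leq C\delta/r$.
\end{lemma}

\begin{proof}
Let $x_0=0$, and $m(s):=-\kappa-4nM(1+s)/r$. By \eqref{aver} and Fubini's theorem, we can choose $\kappa\in[\delta/r,2\delta/r]$ so that the integral of $1/\omega_m$ over $\{\omega_m>0\}\cap[-1,-1+\delta]$ is at most $C\delta(r/\delta)^{1/p}$. This is less than $r/2$ when $r\geq C$. Let $s_*$ be the largest $s\leq-1+\delta$ with $(W+m)(s)\leq0$. Then $W(s_*)\leq C\delta/r$, and we may assume that $s_*<-1+\delta$. Let $G$ be the primitive of $1/\omega_m$ on $[s_*,-1+\delta]$ with $G(s_*)=r/2$. We apply Lemma \ref{lcomp} in $B_r$, with
\[
\psi(x)=G^{-1}(|x|),\qquad \nu(x)=\frac{x}{\max(|x|,r/2)}.
\]
We have $\psi=-1+\delta$ on $\partial B_r$, and \eqref{strict} holds because $\dv\nu\leq2n/r$. Hence $u(0)\leq\psi(0)=s_*$.
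\end{proof}

Next, we turn Lemma \ref{lcomp} into a curvature inequality. Let $m$ be Lipschitz, and let $s_*\in[-1,1)$ be such that $\omega:=\omega_m$ is positive on $(s_*,1]$, and $1/\omega$ is integrable there. Let $G$ be a primitive of $1/\omega$ on $[s_*,1]$, and let $K$ be the closure of $\{u>s_*\}$. To each $x\in K$ we attach the radius $r(x):=G(u(x))$. When $r(x)>0$, the lower hemisphere of $B_{r(x)}(x)$ is the graph of
\begin{equation}\label{hemi}
S_x(y):=x_n-\sqrt{r(x)^2-|y-x'|^2}.
\end{equation}
The principal curvatures of a graph are taken with respect to the upward normal, so that those of $S_x$ equal $1/r(x)$.

\begin{lemma}\label{lcurv}
Let $x_0\in K$, $s_0:=u(x_0)$, $r_0:=r(x_0)$, and $|y_0-x_0'|<r_0$. If $s_0=s_*$, assume that $\omega(s_*)=0$. Suppose that
\begin{itemize}
\item[(a)] $\zeta$ is a function with a second order Taylor expansion at $y_0$, such that $\zeta(y_0)=S_{x_0}(y_0)$, and $\zeta(y)\leq S_x(y)$ for all $y$ near $y_0$ and all $x\in K$ near $x_0$;
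\item[(b)] for some $\lambda\in\R$ and $c>0$, we have $m'-\lambda\omega^{p-1}\leq-c$ a.e. in a neighbourhood of $s_0$ in $[s_*,1]$.
\end{itemize}
Then the principal curvatures $k_i$ of the graph of $\zeta$ at $y_0$ satisfy $r_0k_i<1$, and
\begin{equation}\label{curv}
\sum_{i=1}^{n-1}k_i\leq\sum_{i=1}^{n-1}\frac{k_i}{1-r_0k_i}\leq\lambda.
\end{equation}
In particular, $\lambda>-(n-1)/r_0$.
\end{lemma}

\begin{proof}
By (a), we have $r_0k_i\leq1$. The first inequality in \eqref{curv} is elementary, and the last assertion follows from \eqref{curv}, since $k_i/(1-r_0k_i)>-1/r_0$. Suppose by contradiction that the second sum, understood as $+\infty$ if some $r_0k_i=1$, is greater than $\lambda$.

We subtract a small multiple of $|y-y_0|^2$ from the Taylor polynomial of $\zeta$, and call $\Gamma$ the graph of the resulting polynomial over a small closed ball centered at $y_0$. Its curvatures $\hat k_i$ at $z:=(y_0,\zeta(y_0))$ satisfy $r_0\hat k_i<1$ and $\sum\hat k_i/(1-r_0\hat k_i)>\lambda$. By (a), for $x\in K$ near $x_0$, the surface $\Gamma$ does not meet the open ball $B_{r(x)}(x)$, and can meet its closure only at $z$. In particular, $z$ is the unique point of $\Gamma$ nearest to $x_0$. Therefore $\phi:=\dist(\cdot,\Gamma)$ is smooth near $x_0$, with
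\[
|\nabla\phi|=1,\qquad\Delta\phi(x_0)=-\sum\frac{\hat k_i}{1-r_0\hat k_i}<-\lambda.
\]
Moreover, $G(u)\leq\phi$ on $K$ near $x_0$, and equality is only possible on the line normal to $\Gamma$ at $z$.

To make this contact strict, we perturb $m$. Let $I=[s_1,s_2]$ be a small neighbourhood of $s_0$ in $[s_*,1]$, with $s_1>s_*$ unless $s_0=s_*$. For small $\epsilon>0$, let $\hat m(s):=m(s)+\epsilon(s-s_0)$ and $\hat\omega:=\omega_{\hat m}$. Let $\hat G$ be the primitive of $1/\hat\omega$ on $I$ with $\hat G(s_0)=r_0$. Then $\hat G<G$ on $I\setminus\{s_0\}$. Consequently, if $A$ is a small ball centered at $x_0$, we have $\hat G(u)<\phi$ on $(K\cap\overline A)\setminus\{x_0\}$. By (b), we also have
\[
\hat\omega(s)^{p-1}\Delta\phi(x)+\hat m'(s)<0\quad\text{for }x\in A\text{ and a.e. }s\in I.
\]

Now, let $\psi:=\hat G^{-1}(\phi-t)$, with $t>0$ so small that $\hat G(u)\leq\phi-t$ on $K\cap\partial A$. Then $u\leq\psi$ on $\partial A$, since $u\leq s_*\leq\psi$ outside $K$. If $s_0>s_*$, we take $A$ and $t$ small enough to have $\psi>s_1$ in $A$, and we notice that $\psi(x_0)<u(x_0)$. If $s_0=s_*$, then $\hat\omega(s_*)=0$, and $\psi=s_*$ near $x_0$, whereas $u>s_*$ at points arbitrarily close to $x_0$. In both cases the set $A\cap\{u>\psi\}$ is nonempty, and Lemma \ref{lcomp} applies with $\hat m$ and $\nu=\nabla\phi$. This is a contradiction.
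\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Given $\kappa\in(0,\frac12)$, let $\epsilon:=\kappa/M$, and let $m$ be the Lipschitz solution on $[-1,1]$ of the Carath\'eodory equation
\[
m'(s)=-\epsilon s\,\omega_m(s)^{p-1},\qquad m(0)=\kappa.
\]
It satisfies $\kappa/2\leq m\leq\kappa$. Let $G$ be a primitive of $1/\omega_m$. It suffices to prove that $G(u)$ is $1$-Lipschitz, since this gives $|\nabla u|^p\leq p'(W(u)+\kappa)$. Suppose that
\[
2\gamma:=\sup\big\{G(v(x))-G(v(z))-|x-z|:\ v\text{ a minimizer},\ x,z\in\R^n\big\}>0.
\]
By Lemmas \ref{lcont} and \ref{lglue}, the supremum is attained, and we may choose a maximizing triple for which $|x-z|$ is minimal. We call $u$ the minimizer in this triple. After a rigid motion, and after adding a constant to $G$, the two points are $\pm\ell e_n$ with $\ell>0$, and $G(u(\pm\ell e_n))=\pm(\ell+\gamma)$. The functions $r^\pm:=\pm G(u)-\gamma$ satisfy
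\begin{equation}\label{disj}
r^+(x)+r^-(z)\leq|x-z|\quad\text{for all }x,z,\qquad r^\pm(\pm\ell e_n)=\ell.
\end{equation}
It follows that $r^\pm(0)\leq0$, and in fact $r^\pm(0)<0$ by the minimality of $\ell$.

Let $U^\pm$ be the union of the open balls $B_{r^\pm(x)}(x)$ with $r^\pm(x)>0$. By \eqref{disj}, these two sets are disjoint, and they contain the tangent balls $B_\ell(\pm\ell e_n)$. Since $r^+$ is bounded, and negative near the origin, a ball of the first family passing close to the origin has its radius between two positive constants. As it does not meet $B_\ell(-\ell e_n)$, its center lies in a direction close to $e_n$. Hence, near the origin, $U^+$ is the epigraph of a function $\zeta^+$ which is a minimum of lower hemispheres, uniformly bounded in $C^2$. In particular, $\zeta^+$ is semiconcave. Likewise, $U^-$ is the subgraph of a semiconvex function $\zeta^-\leq\zeta^+$. We have $\zeta^\pm(0)=0$, and $\nabla\zeta^\pm(y)\to0$ as $y\to0$.

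Let $s^\pm:=G^{-1}(\pm\gamma)$, and let $H^\pm$ be the sum of the principal curvatures of the graph of $\zeta^\pm$. At the centers of the balls of the first family, we have $u>s^+$. Thus, Lemma \ref{lcurv} applies with $s_*=-1$ and $\lambda=-\epsilon s^+$. Using also the symmetry \eqref{sym}, we obtain
\begin{equation}\label{HH}
H^+\leq-\epsilon s^+<-\epsilon s^-\leq H^-
\end{equation}
at the points of twice differentiability. On the other hand, the semiconvex function $\zeta^--\zeta^+$ has a maximum at $0$. By Alexandrov's theorem and Jensen's lemma (cf. \cite[Theorem A.2, Lemma A.3]{cil}), there are points $y_j\to0$ at which both functions are twice differentiable, and
\[
-cI\leq D^2\zeta^-(y_j)\leq D^2\zeta^+(y_j)+o(1)I\leq cI,
\]
with $c$ independent of $j$. Therefore $H^-(y_j)\leq H^+(y_j)+o(1)$, in contradiction with \eqref{HH}. This proves the gradient bound.

The gradient bound is equivalent to $|\nabla u|^p\leq\LL(u)$. By the Pohozaev identity \eqref{poh}, it follows that $(n-1)E(u,B_r(x))\leq r\frac{\dd}{\dd r}E(u,B_r(x))$ for a.e. $r$, which is the second assertion.
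\end{proof}

Before proving Proposition \ref{prop2}, we show that a flat minimizer is close to a single translate of $g$ on most vertical lines. We set $Z(x):=x_n-G_0(u(x))$ where $|u|<1$.

\begin{lemma}\label{lcol}
Fix $\eta$, and positive numbers $\theta_0,\ell,\delta$. Let $u$ be $(R,\theta)$-flat in the direction $e_n$, with $\theta\geq\theta_0$. Let $\Sigma$ be the set of $y\in B'_{3R/4}$ for which there are $t_1,t_2\in[-\theta-\ell,\theta+\ell]$ such that
\[
|u(y,t_1)|,\ |u(y,t_2)|\leq1-\beta/2,\qquad|Z(y,t_1)-Z(y,t_2)|\geq\delta.
\]
Then $R^{1-n}|\Sigma|\to0$ as $\theta/R\to0$, uniformly with respect to $u$ and $\theta$.
\end{lemma}

\begin{proof}
We notice that $R\to\infty$ and $a=\theta/R^2\to0$, as $\theta/R\to0$. Let $\Omega_0$ be a primitive of $\omega_0^{p-1}$, and $\sigma:=\Omega_0(1)-\Omega_0(-1)$. By Young's inequality, $X:=\LL(u)-\partial_n\Omega_0(u)\geq0$. Fix $L>\ell+1$, and set
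\[
Q:=B'_{3R/4}\times(-\theta-L,\theta+L),\qquad d:=2-g_a^-(L)+g_a^+(-L).
\]
By \eqref{flat}, both $u$ and $\psi(x):=g(x_n)$ are within $d$ of $\sign x_n$, when $|x'|<R$ and $\theta+L\leq|x_n|\leq\theta+L+2$. Hence \eqref{glue1} gives
\[
E(u,Q)\leq\sigma|B'_{3R/4}|+CdR^{n-1}+C(\theta+L)R^{n-2},
\]
while $\int_Q\partial_n\Omega_0(u)\geq(\sigma-Cd)|B'_{3R/4}|$. Letting $\theta/R\to0$, and then $L\to\infty$, we see that the integral of $X$ over $B'_{3R/4}\times(-\theta-\ell,\theta+\ell)$ is $o(R^{n-1})$.

It remains to bound $\int_{t_1}^{t_2}X(y,t)\,\dd t$ from below by a positive constant, for a.e. $y\in\Sigma$, where $t_1<t_2$. Here the constants may depend on $\beta$ and $\delta$. Let $v:=u(y,\cdot)$. If $|v|>1-\beta/4$ somewhere in $[t_1,t_2]$, then $v$ crosses downwards one of the two intervals $\pm[1-\beta/2,1-\beta/4]$. In this case the bound follows from $X\geq\max(0,-\partial_n\Omega_0(u))$. Otherwise $\omega_0(v)^p\geq c>0$ on $[t_1,t_2]$, and
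\[
X\geq\omega_0(v)^p\,Y\big((G_0(v))'\big),\qquad Y(q):=\frac{|q|^p}p+\frac1{p'}-q.
\]
The function $Y\geq0$ is convex, and vanishes only at $1$. Let $q$ be the mean value of $(G_0(v))'$ on $[t_1,t_2]$. We know that $(t_2-t_1)|q-1|\geq\delta$, and that $(t_2-t_1)|q|$ is bounded. It follows that $|q-1|$ is bounded below, and so $Y(q)\geq c'|q-1|$ with $c'>0$. By Jensen's inequality, $\int_{t_1}^{t_2}X\geq c(t_2-t_1)Y(q)\geq cc'\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $u$ be $(R,\theta)$-flat in the direction $e_n$, with $u(0)=0$ and $\theta\geq\theta_0$. We put
\[
\epsilon:=\theta/R,\qquad a_0:=\theta/R^2,\qquad\rho:=\eta/a_0,\qquad\mathcal C:=B'_R\times(-\rho,\rho).
\]
In Steps 1--3, $\eta$ and $\theta_0$ are fixed, $\epsilon$ is small in terms of them, and $o(\cdot)$ refers to the limit $\epsilon\to0$. In this limit, $a_0$, $R/\rho$ and $\theta/\rho$ tend to $0$. The constants $C$ do not depend on $\eta$ or $\theta_0$.

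\emph{Step 1: the envelope.} Since $\mu\leq-\eta$ on $[-1,-\frac12]$, and $\mu\geq\eta$ on $[\frac12,1]$, inequality \eqref{aver} provides $a\in[a_0,2a_0]$ such that
\[
\int_{s_a}^1\frac{\dd s}{\omega_{a\mu}(s)}\leq C(\eta a_0)^{-1/p}=o(\rho).
\]
Let $K$ be the closure of $\mathcal C\cap\{u>s_a\}$. For $x\in K$, we set
\[
D(x):=G_a(u(x)),\qquad r(x):=\rho+D(x)\in[\rho/2,2\rho].
\]
With the notation \eqref{hemi}, we define the semiconcave function
\[
\zeta(y):=\min_{x\in K}S_x(y),\qquad y\in B'_{R/2},
\]
and we call a point $x$ where the minimum is attained a \emph{contact point} of $y$. From \eqref{flat} and $g_{a_0}^+\leq g_a^+$, we get $x_n-D(x)\geq-\theta$ on $K$. We also have
\[
S_x(y)+\rho\geq x_n-D(x)+\frac{|y-x'|^2}{4\rho}.
\]
Moreover, \eqref{flat} shows that $u(y,t)=0$ for some $|t|\leq\theta$, and for every such $t$,
\begin{equation}\label{zero}
\zeta(y)+\rho\leq t.
\end{equation}
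Thus, every contact point satisfies
\begin{equation}\label{cont}
-\theta\leq x_n-D(x)\leq\zeta(y)+\rho\leq\theta,\qquad|y-x'|^2\leq8\theta\rho=8\eta R^2.
\end{equation}
In particular $|x'|<3R/4$ and $x_n=o(\rho)$, so $x$ lies in the open cylinder $\mathcal C$. It also follows that $|\nabla\zeta|=o(1)$ uniformly.

\emph{Step 2: curvature.} Let $\mathcal R$ be the set of points where $\zeta$ is twice differentiable in the sense of Alexandrov. It has full measure. Let $y\in\mathcal R$, and let $x$ be a contact point. We apply Lemma \ref{lcurv} with $m=a\mu$, $s_*=s_a$, and $G=\rho+G_a$. If $|u(x)|>1-\beta$, then by \eqref{mu} we have $m'\leq-2nM/\rho$ near $u(x)$. In that case (b) holds with $\lambda=-(n-1)/r(x)$, which is impossible. Hence
\begin{equation}\label{middle}
|u(x)|\leq1-\beta,\qquad|D(x)|<\ell:=1+\max_{|s|\leq1-\beta}|G_0(s)|.
\end{equation}
Next, $m'\leq0$ outside $[-\frac12,\frac12]$, while on this interval $m'=4\eta a$ and $\omega^{p-1}\geq1/C$. Thus (b) holds with $\lambda=C\eta a_0$, and
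\begin{equation}\label{curv2}
r(x)k_i<1,\qquad\sum k_i\leq\sum\frac{k_i}{1-r(x)k_i}\leq C\eta a_0.
\end{equation}
Since $k_i\leq2/\rho$, we deduce that
\[
\Delta\zeta\leq\sqrt{1+|\nabla\zeta|^2}\,\Big(\sum k_i+\frac2\rho|\nabla\zeta|^2\Big)\leq C\eta a_0\quad\text{on }\mathcal R.
\]
By semiconcavity, the resulting bound also holds in the sense of distributions. In other words, the function $\xi(y):=(\zeta(Ry)+\rho)/\theta$ satisfies
\begin{equation}\label{super}
|\xi|\leq1,\qquad\Delta\xi\leq C\eta\quad\text{in }B'_{1/2}.
\end{equation}

\emph{Step 3: the measure of the contact set.} For $y\in\mathcal R$, let $\mathbf n(y)$ be the upward unit normal to the graph of $\zeta$. The contact point is then $x=(y,\zeta(y))+r(x)\mathbf n(y)$. We set $\rho_1:=\rho-\ell<r(x)$, and
\[
P(y):=(y,\zeta(y))+\rho_1\mathbf n(y),\qquad\Phi(y):=P(y)'.
\]
The ball $B_{\rho_1}(P(y))$ is tangent to $B_{r(x)}(x)$ from the inside. Therefore
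\[
\zeta(w)\leq P(y)_n-\sqrt{\rho_1^2-|w-\Phi(y)|^2}\quad\text{for }w\in B'_{R/2},
\]
with equality exactly at $w=y$. If we had $\Phi(y)=\Phi(w)$ with $w\neq y$, this would give $P(w)_n<P(y)_n$, and in the same way $P(y)_n<P(w)_n$. So $\Phi$ is injective on $\mathcal R$.

The map $\Phi$ is differentiable relative to $\mathcal R$, with Jacobian $\prod(1-\rho_1k_i)$. Since $k/(1-tk)$ is nondecreasing in $t$, \eqref{curv2} yields
\[
\sum\frac1{1-\rho_1k_i}=n-1+\rho_1\sum\frac{k_i}{1-\rho_1k_i}\leq n-1+C\eta^2.
\]
By the inequality of arithmetic and geometric means, and the area formula,
\begin{equation}\label{abp}
|\Phi(S)|\geq(1-C\eta^2)|S|\quad\text{for every measurable }S\subset\mathcal R.
\end{equation}
Finally, we have $|\Phi(y)-y|\leq\sqrt{8\eta}\,R$, and $|\Phi(y)-x'|\leq2\ell|\nabla\zeta(y)|=o(1)$. We now use \eqref{cont}, \eqref{middle}, the uniform continuity of $u$, and the convergence $G_a\to G_0$. They show that for small $\epsilon$, the point $\bar x:=(\Phi(y),x_n)$ satisfies
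\begin{equation}\label{low}
|\bar x_n|\leq\theta+\ell,\qquad|u(\bar x)|\leq1-\beta/2,\qquad Z(\bar x)\leq\theta\,\xi(y/R)+\eta\theta_0.
\end{equation}

By the symmetry \eqref{sym}, the lower bound in \eqref{flat} gives in the same way a function $\tilde\xi$ and a map $\tilde\Phi$. They satisfy $|\tilde\xi|\leq1$ and $\Delta\tilde\xi\geq-C\eta$, as well as \eqref{abp} and \eqref{low}, where the last inequality becomes $Z(\bar x)\geq\theta\,\tilde\xi(y/R)-\eta\theta_0$. In view of \eqref{zero},
\begin{equation}\label{order}
\xi\leq\tilde\xi,\qquad\xi(0)\leq0\leq\tilde\xi(0).
\end{equation}

\emph{Step 4: the harmonic limit.} Let $C_0=C_0(n)$ be such that every harmonic function $h:B'_{1/2}\to[-1,1]$ satisfies
\[
|\nabla h(0)|\leq C_0,\qquad|h(y)-h(0)-\nabla h(0)\cdot y|\leq C_0|y|^2\quad\text{for }|y|\leq\tfrac14.
\]
We fix $\tau\in(0,\frac18]$ with $10C_0\tau\leq1$. Suppose that the proposition fails for this $\tau$, and for each term of a sequence $\eta_j\to0$. Then for every $j$, there are $\theta_{0,j}>0$ and counterexamples with arbitrarily small $\epsilon$. We pick one, with $\epsilon$ so small that $\epsilon\leq\eta_j$, that Steps 1--3 apply, and that
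\begin{equation}\label{few}
|\Sigma_j|\leq\eta_jR_j^{n-1}.
\end{equation}
Here $\Sigma_j$ is the set of Lemma \ref{lcol}, with $\delta=\eta_j\theta_{0,j}$, and with $\ell$ as in \eqref{middle}.

By \eqref{super}, along a subsequence, $\xi_j\to h$ and $\tilde\xi_j\to\tilde h$ in $L^1(B'_{1/2})$ and a.e. The limits satisfy $\Delta h\leq0\leq\Delta\tilde h$, and $h\leq\tilde h$. We claim that $h=\tilde h$ a.e.

Otherwise, by Lebesgue's density theorem, there are numbers $b<\tilde b$, and a ball $B$ with closure in $B'_{1/2}$, such that $h<b$ and $\tilde h>\tilde b$ on more than $\frac9{10}$ of $B$. Consider the images of the sets
\[
R_j\big(B\cap\{\xi_j<b\}\big)\quad\text{and}\quad R_j\big(B\cap\{\tilde\xi_j>\tilde b\}\big)
\]
under $\Phi_j$ and $\tilde\Phi_j$ respectively. By \eqref{abp}, for large $j$, each image has measure at least $\frac8{10}|R_jB|$. Both maps move points by at most $\sqrt{8\eta_j}\,R_j$, so the two images lie in a ball of measure $\frac{11}{10}|R_jB|$. Their intersection has therefore measure at least $\frac12|R_jB|$. By \eqref{low} and its counterpart, this intersection is contained in $\Sigma_j$ as soon as $3\eta_j\leq\tilde b-b$. This contradicts \eqref{few}, and proves the claim.

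Thus $h=\tilde h$ is harmonic. The mean value inequality on balls of radius $\frac18$ gives
\begin{equation}\label{unif}
\xi_j\geq h-\delta_j,\qquad\tilde\xi_j\leq h+\delta_j\quad\text{on }\overline{B'_{1/4}},\qquad\text{with }\delta_j\to0.
\end{equation}
From \eqref{order}, we conclude that $h(0)=0$.

\emph{Step 5: conclusion.} We take $j$ large, and drop the index. Let $q:=\nabla h(0)$, $\theta':=\tau\theta/2$, and $e:=(-\epsilon q,1)/\sqrt{1+\epsilon^2|q|^2}$. By \eqref{unif} and the choice of $\tau$, the flat disc
\[
\Pi:=\{(y,\ \epsilon q\cdot y-\rho-\theta'):\ |y|\leq2\tau R\}
\]
lies below the graph of $\zeta$. Hence $r(x)\leq\dist(x,\Pi)$ for every $x\in K$.

Let $a':=\theta'/(\tau R)^2$, so that $a'\geq2a_0\geq a$. Let $\mathcal C'$ be the cylinder in the definition of $(\tau R,\theta')$-flatness in the direction $e$. Its half-height is at most $\rho/2$, and $\epsilon\rho=\eta R$. As $\eta$ is small, it follows that $\mathcal C'\subset\mathcal C$, that $\mathcal C'$ lies above the hyperplane containing $\Pi$, and that its orthogonal projection onto this hyperplane is contained in $\Pi$. Consequently, for $x\in K\cap\mathcal C'$,
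\[
\rho+D(x)\leq\dist(x,\Pi)=x\cdot e+\frac{\rho+\theta'}{\sqrt{1+\epsilon^2|q|^2}}\leq x\cdot e+\rho+\theta'.
\]
Since $u\leq s_a$ in $\mathcal C\setminus K$, we obtain
\[
u(x)\leq g_a^+(x\cdot e+\theta')\leq g_{a'}^+(x\cdot e+\theta')\quad\text{in }\mathcal C'.
\]
The lower bound follows from $\tilde\xi$ in the same way, with the same vector $e$. So $u$ is $(\tau R,\theta')$-flat, and it is not a counterexample.
\end{proof}

To start the iteration, we need one more consequence of Proposition \ref{prop1}.

\begin{lemma}\label{lunif}
Let $R_j\to\infty$, and suppose that $u(R_j\,\cdot)$ converges to $-1$ (resp. $1$) in $L^1_{\mathrm{loc}}(O)$, where $O$ is an open set. Then the convergence is locally uniform in $O$.
\end{lemma}

\begin{proof}
Let $\overline{B_{4r}(z)}\subset O$. By \eqref{glue2} with $\psi\equiv-1$, we have $E(u,R_jB_{2r}(z))=o(R_j^{n-1})$. On the other hand, if $|u(x)|\leq1-\delta$, then $E(u,B_1(x))\geq c_\delta>0$ by Lemma \ref{lcont}. Proposition \ref{prop1} then gives $E(u,B_{rR_j}(x))\geq c_\delta(rR_j)^{n-1}$ for large $j$. Therefore $|u|>1-\delta$ in $R_jB_r(z)$ for large $j$. By continuity, $u<-1+\delta$ there.
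\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The function $u$ changes sign, so after a translation we have $u(0)=0$. Let $\tau$ and $\eta$ be given by Proposition \ref{prop2}. We fix $\theta_0>0$, and the corresponding $\epsilon_0$.

We first check that $u$ is $(R,\theta)$-flat in the direction $e_n$, for $R=R_j$ large and $\theta=\epsilon_0R$. Here $a=\epsilon_0/R$, and the cylinder in \eqref{flat} is a fixed cylinder dilated by $R$. Since $G_a(1)\leq C(\eta a)^{-1/p}=o(R)$, we have $g_a^+(x_n+\theta)=1$ when $x_n\geq-\theta/2$. Now let $x$ be a point of the cylinder with $x_n<-\theta/2$, and let $\delta\in(0,\frac12)$. For large $j$, independently of $x$, Lemma \ref{lunif} gives $u\leq-1+\delta$ in $B_{\theta/4}(x)$. By Lemma \ref{ldecay}, $u(x)\leq s_*\leq-\frac12$ with $W(s_*)\leq C\delta/\theta$. If we choose $\delta$ so that $C\delta\leq\eta\epsilon_0^2$, then $W(s_*)\leq\eta a\leq-a\mu(s_*)$. Hence
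\[
u(x)\leq s_*\leq s_a\leq g_a^+(x_n+\theta).
\]
The lower bound follows from the symmetry \eqref{sym}.

Next, we apply Proposition \ref{prop2} repeatedly, as long as the height is at least $\theta_0$. Each application divides the ratio of the height to the radius by $2$, and the number of applications tends to infinity with $j$. In this way, we find that $u$ is $(\hat R_j,\hat\theta_j)$-flat in some direction $\hat e_j$, with $\tau\theta_0/2\leq\hat\theta_j<\theta_0$ and $\hat R_j\to\infty$. The corresponding cylinders exhaust $\R^n$, and $\hat\theta_j/\hat R_j^2\to0$. Passing to the limit in \eqref{flat} along a subsequence, we obtain a unit vector $e$ such that
\[
g(x\cdot e-\theta_0)\leq u(x)\leq g(x\cdot e+\theta_0)\quad\text{in }\R^n.
\]
Finally, we let $\theta_0\to0$, and take a limit of the vectors $e$. This gives $u(x)=g(x\cdot e)$, and the hypothesis forces $e=e_n$.
\end{proof}

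\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{lblow}, along a sequence $R_j\to\infty$, the functions $u(R_j\,\cdot)$ converge to $\mathbf 1_F-\mathbf 1_{F^c}$, where $F$ is a perimeter minimizer in $\R^n$. Since $|u|<1$ at some point, Lemma \ref{lunif} shows that neither $F$ nor its complement is negligible. Such a set is a half-space if $n\leq7$. The same is true if $n=8$ and $\mathbf 1_F$ is monotone in one direction, that is, if $F$ is a generalized epigraph (cf. \cite[Chapter 17]{giusti}; these two facts are used in the same way in \cite{savin1}). After a rotation, and after translating $u$, we can apply Theorem \ref{th2}, because Lemma \ref{lunif} also shows that the boundary of the half-space passes through the origin.
\end{proof}

\section{Continuity, energy estimates and Pohozaev identity}\label{sec4}

The results of this section are well known for smooth potentials. We include the short arguments needed under $\mathbf{H_1}$ and $\mathbf{H_2}$.

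\begin{lemma}\label{lcont}
There is $\alpha\in(0,1)$ such that every minimizer satisfies $|u(x)-u(z)|\leq C|x-z|^\alpha$ in $\R^n$.
\end{lemma}

\begin{proof}
Truncating a competitor at the levels $\pm1$ does not increase its gradient. Hence $u$ is a bounded quasi-minimum of $\int(|\nabla v|^p+1)$, with constant $1+p\sup W$. The interior H\"older estimate of Giaquinta and Giusti \cite{gigi} for quasi-minima applies in every unit ball.
\end{proof}

\begin{lemma}\label{lglue}
Let $u$ be a minimizer, let $A$ be a bounded convex open set, and let $\psi:\R^n\to[-1,1]$ be Lipschitz. Then, with $C$ depending also on a bound for $|\nabla\psi|$,
\begin{equation}\label{glue1}
E(u,A)\leq E(\psi,A)+C\big|\{0<\dist(\cdot,A)<|u-\psi|\}\big|.
\end{equation}
For concentric balls with radii $r_1<r_2$, we have
\begin{equation}\label{glue2}
E(u,B_{r_1})\leq E(\psi,B_{r_2})+\frac C{r_2-r_1}\int_{B_{r_2+2}\setminus B_{r_1}}|u-\psi|.
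\end{equation}
Moreover, $E(u,B_r)\leq Cr^{n-1}$ for $r\geq1$, and a locally uniform limit of minimizers is a minimizer.
\end{lemma}

\begin{proof}
Let $d:=\dist(\cdot,A)$, and $v:=\max(\psi-d,\min(u,\psi+d))$. This function lies between $u$ and $\psi$. It equals $\psi$ in $A$, and it equals $u$ where $d\geq|u-\psi|$, in particular where $d\geq2$. Elsewhere $v=\psi\pm d$, so that $|\nabla v|\leq|\nabla\psi|+1$. Comparing $u$ with $v$ gives \eqref{glue1}. We obtain \eqref{glue2} by taking $A=B_r$ and averaging over $r\in(r_1,r_2)$. The energy bound follows from \eqref{glue1} with $\psi\equiv1$.

Now let $u_j\to u$ locally uniformly, where the $u_j$ are minimizers. By the energy bound, the convergence is also weak in $W^{1,p}_{\mathrm{loc}}$. Let $\psi$ be a competitor for $u$ in a ball $A$, extended by $u$ outside $A$. The same construction gives
\[
E(u_j,A)\leq E(\psi,A)+C\int_{\{0<d<|u_j-u|\}}(1+|\nabla u|^p).
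\]
The last term tends to $0$. By weak lower semicontinuity, Fatou's lemma and $\mathbf{H_1}$, we conclude that $E(u,A)\leq E(\psi,A)$.
\end{proof}

Next, we adapt the convergence theorem of Modica \cite{mod2}.

\begin{lemma}\label{lblow}
Let $u$ be a minimizer, and $R_j\to\infty$. Along a subsequence, $u(R_j\,\cdot)\to\mathbf 1_F-\mathbf 1_{F^c}$ in $L^1_{\mathrm{loc}}(\R^n)$, where $F$ minimizes the perimeter in every ball.
\end{lemma}

\begin{proof}
Let $u_j:=u(R_j\,\cdot)$. Let $\Omega_0$ be a primitive of $\omega_0^{p-1}$, which is strictly increasing, and let $\sigma:=\Omega_0(1)-\Omega_0(-1)$. Since $|\nabla\Omega_0(u)|\leq\LL(u)$, the energy bound shows that $\Omega_0(u_j)$ is bounded in $BV_{\mathrm{loc}}$, and that $W(u_j)\to0$ in $L^1_{\mathrm{loc}}$. Thus a subsequence of $u_j$ converges a.e., and by $\mathbf{H_1}$ and $\mathbf{H_2}$ the limit has the form $\mathbf 1_F-\mathbf 1_{F^c}$. In addition,
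\[
\sigma\Per(F,B_r)\leq\liminf_{j\to\infty}R_j^{1-n}E(u,B_{rR_j}).
\]
Let $F'$ be a set of locally finite perimeter which coincides with $F$ outside a compact subset of $B_r$, and let $r_2>r$. We choose bounded smooth sets $F_k\to F'$ in $L^1(B_{r_2})$, such that $\limsup_k\Per(F_k,\overline{B_{r_2}})\leq\Per(F',\overline{B_{r_2}})$. The profile $\gamma_\kappa$ associated with the constant $m\equiv\kappa\in(0,1)$ reaches $\pm1$ in finite time, and its energy is at most $\sigma_\kappa:=\int_{-1}^1\omega_\kappa^{p-1}$. We use \eqref{glue2} with the radii $rR_j$ and $r_2R_j$, taking for $\psi$ the composition of $\gamma_\kappa$ with the signed distance to $R_j\partial F_k$, positive in $R_jF_k$. As $j\to\infty$, we get
\[
\sigma\Per(F,B_r)\leq\sigma_\kappa\Per(F_k,\overline{B_{r_2}})+\frac C{r_2-r}\big|(F_k\triangle F')\cap B_{r_2}\big|.
\]
Letting successively $k\to\infty$, $\kappa\to0$ and $r_2\to r$, we obtain $\Per(F,B_r)\leq\Per(F',\overline{B_r})$. Since $\Per(F',\partial B_r)=0$ for a.e. $r$, the set $F$ is a perimeter minimizer.
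\end{proof}

Finally, we need the Pohozaev identity. For $p=2$ and lower semicontinuous potentials, it is proved in \cite[Lemma 4.1]{smy}.

\begin{lemma}\label{lpoh}
Let $u$ be a minimizer, and $x_0\in\R^n$. For a.e. $r>0$,
\begin{equation}\label{poh}
\int_{B_r(x_0)}\big(n\LL(u)-|\nabla u|^p\big)=r\int_{\partial B_r(x_0)}\big(\LL(u)-|\nabla u|^{p-2}|\partial_ru|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Given $V\in C_c^\infty(\R^n;\R^n)$, we compare $u$ with $u\circ(\mathrm{id}+tV)^{-1}$. After a change of variables, the potential energy becomes $\int W(u)\det(I+tDV)$, which is smooth in $t$. Differentiating at $t=0$, we find
\[
\int_{\R^n}\big(\LL(u)\dv V-|\nabla u|^{p-2}\,\nabla u\cdot DV\,\nabla u\big)=0.
\]
We take $V=\chi(|x-x_0|)(x-x_0)$, and let $\chi$ tend to the characteristic function of $[0,r]$. This gives \eqref{poh}.
\end{proof}

\end{document}
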